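\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmu}{\tilde\mu}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\dft}{\operatorname{def}}

\title{Hereditary stability and the Thompson group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a nonamenable ergodic probability measure preserving equivalence relation in which every aperiodic subrelation has ergodic components that are stable in the sense of Jones and Schmidt. It is generated by the Thompson group $F$ permuting independent labels on the dyadic rationals. Thus the measurable von Neumann problem has a negative answer even if free actions of free groups are replaced by arbitrary strongly ergodic relations, or by arbitrary prime relations. We also obtain a nonamenable $\mathrm{II}_1$ factor with a Cartan subalgebra such that all intermediate subfactors are McDuff.
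\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{section:introduction}

This paper decides whether the amenability of a measured equivalence relation can be recognized from the stability of its subrelations. All equivalence relations are Borel, have countable classes and preserve a probability measure. Such a relation is \emph{aperiodic} if almost all its classes are infinite. We write $\cR_0$ for the aperiodic ergodic hyperfinite relation. Following Jones and Schmidt \cite{JS87}, an ergodic relation $\cS$ is \emph{stable} if $\cS\cong\cS\times\cR_0$.

Let us first recall the background. By the theorem of Connes, Feldman and Weiss \cite{CFW81}, amenable relations are hyperfinite. So every aperiodic subrelation of an amenable relation has ergodic components isomorphic to $\cR_0$, and these are stable. The measurable von Neumann problem asks for a strong converse: does every nonamenable relation contain the orbits of a free action of the free group $\mathbb F_2$? Gaboriau and Lyons \cite{GL09} proved this for Bernoulli shifts with base $[0,1]$, and Bowen, Hoff and Ioana \cite{BHI18} proved it for Bernoulli extensions with nonatomic base. For Bernoulli shifts, Chifan and Ioana \cite{CI10} showed moreover that every subrelation splits into a hyperfinite part and strongly ergodic parts.

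Very recently the problem was solved in the negative by Jiang and Wu \cite{JW26}, with the following example. Let $D$ be the set of dyadic rationals in $(0,1)$. Let $X\subset[0,1]^D$ be the conull set of injective maps, equipped with the product $\mu$ of Lebesgue measures. The Thompson group $F$ acts on $(X,\mu)$ by
\[
(gx)(t)=x(g^{-1}t).
\]
This action is free, measure preserving and ergodic. Its orbit relation, denoted by $\cR$ throughout, is nonamenable because $F$ is nonamenable \cite{OA26} (see also \cite{KL26}). According to \cite[Theorem C]{JW26}, every subrelation of $\cR$ has cost at most one.

Cost one excludes free groups, but it is compatible with strong ergodicity, as products of two strongly ergodic relations show. One may therefore still hope to detect nonamenability by a strongly ergodic component of a subrelation, as in \cite{CI10}. Alternatively one may look for a prime component, that is, one which is not a product of two aperiodic relations. Both hopes require a positive answer to a much weaker form of the von Neumann problem:
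\begin{center}
\emph{Does every nonamenable relation contain an aperiodic subrelation\\ whose ergodic components fail to be stable?}
\end{center}
Here, and in what follows, a \emph{subrelation} may be defined on any Borel set of positive measure, which carries the normalized measure. To our knowledge the question was open, also with `fail to be stable' replaced by `are strongly ergodic' or by `are prime'. Our main result answers all three versions in the negative.

\begin{Theorem}\label{theorem:main}
Let $\cS$ be an aperiodic subrelation of the nonamenable relation $\cR$. Then almost every ergodic component of $\cS$ is stable.
\end{Theorem}

Stable relations have cost one \cite{Ga00}, so this strengthens the cost bound of Jiang and Wu for $\cR$. It has the following further consequences.

\begin{Corollary}\label{corollary:main}
The relation $\cR$ has the following properties.
\begin{enumerate}
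\item[(i)] For every aperiodic subrelation of $\cR$, almost every ergodic component is neither strongly ergodic nor prime.
\item[(ii)] If a free action of a countably infinite group $\Gamma$ generates a subrelation of $\cR$, then $\Gamma$ admits a free ergodic stable action.
\item[(iii)] Every factor $N$ with $L^\infty(X)\subset N\subset L^\infty(X)\rtimes F$ is McDuff.
\end{enumerate}
\end{Corollary}

It is known that $L(F)$ is McDuff \cite{Jo98}, and that every nontrivial subgroup of $F$ has some free stable action \cite{Tu20}. The mechanism behind such results goes back to Brin and Squier \cite{BS85}: one moves the support of an element off itself and obtains commuting conjugates. For subrelations there are two obstacles. First, the elements of $F$ available at a point $x$ depend measurably on all labels of $x$, so that moves with disjoint supports need not commute. Second, stability is fragile. It does not even pass to finite index extensions \cite{KT20}, so a reduction to a `large' subrelation is not enough.

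To overcome the first obstacle we adapt two ideas of Jiang and Wu. One is to subdivide the interval around equivariantly chosen points, using that such subdivisions are eventually equivariant. The other is to interchange commuting coefficients inside a trace. We combine them with a displacement lemma, obtained from the mean ergodic theorem, and arrive at almost central vectors which are supported in the subrelation itself. For the second obstacle we use the labels as names for breakpoints. This gives a cocycle which is conserved along our almost central vectors and whose level sets are matchings. Cutting along its level sets produces the central sequences required for stability. We use no result of \cite{JW26} in the proof.

The paper is organized as follows. Section \ref{section:preliminaries} fixes notation, recalls the criterion of Jones and Schmidt, and provides two elementary inequalities. Section \ref{section:frames} studies how a subrelation acts on the Cantor set. Its main results are the displacement property in Proposition \ref{proposition:displacement} and the almost invariant frames in Proposition \ref{proposition:frames}. Section \ref{section:stability} contains the central norm estimate, Theorem \ref{theorem:norm}, and derives Theorem \ref{theorem:main} from it.

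\section{Preliminaries}\label{section:preliminaries}

\subsection{The Thompson group $F$ and frames}

The group $F$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all in $D$, and with slopes in $2^{\mathbb Z}$; see \cite{CFP96}. Through binary expansions it also acts on the Cantor set $\Sigma=\{0,1\}^{\mathbb N}$, by homeomorphisms which preserve the lexicographic order. We regard $D$ as an $F$-invariant subset of $\Sigma$, using expansions that end in zeros.

A finite word $a$ determines the \emph{cylinder} $a\Sigma$, whose \emph{depth} is the length of $a$. Deleting the last letter of $a$ gives the \emph{parent} cylinder. An element $g\in F$ is \emph{rigid} on $a\Sigma$ if there is a word $b$ with $g(as)=bs$ for all $s\in\Sigma$. Every $g\in F$ is rigid on all sufficiently deep cylinders. We say that $g$ is \emph{supported in} $U\subset\Sigma$ if it fixes $\Sigma\setminus U$ pointwise.

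\begin{Definition}
A \emph{frame} is a finite set $f$ of cylinders, and $\Fr$ denotes the countable set of all frames. We put $U_f=\Sigma\setminus\bigcup_{I\in f}I$. The frame $gf=\{gI\mid I\in f\}$ is defined if and only if $g$ is rigid on every $I\in f$.
\end{Definition}

This partial action is compatible with products and inverses. Note that
\begin{equation}\label{eq:support}
gf=f\quad\Longrightarrow\quad g\text{ is supported in }U_f.
\end{equation}
Indeed, $g$ preserves the order and permutes the finitely many endpoints of the members of $f$. Hence $gI=I$ for each $I\in f$, and rigidity makes $g$ the identity on $I$.

\subsection{Equivalence relations and stability}

For $(y,x)\in\cR$ let $c(y,x)\in F$ be the unique element with $y=c(y,x)x$. We call $x$ the \emph{source} and $y$ the \emph{target} of this pair, and both are its \emph{endpoints}. The diagonal is denoted by $\Delta$. As usual, $\cR$ carries the measure
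\[
\tmu(V)=\int_X|\{y\mid (y,x)\in V\}|\,d\mu(x)=\int_X|\{x\mid (y,x)\in V\}|\,d\mu(y).
\]
For a subrelation $\cS$, we write $[[\cS]]$ for the Borel partial bijections with graph in $\cS$, and $[\cS]$ for the full group. Countably many involutions in $[\cS]$ generate $\cS$ \cite{FM77}. By Poincar\'e recurrence, aperiodicity passes to restrictions to sets of positive measure.

Each $a\in[[\cR]]$ is a partial isometry in $L(\cR)=L^\infty(X)\rtimes F$, and its trace $\tau(a)$ is the measure of its set of fixed points. We identify $L^2(L(\cR),\tau)$ with $L^2(\cR,\tmu)$, so that $a$ becomes the indicator function of its graph.

\begin{Theorem}[{\cite[Theorem 3.4]{JS87}}]\label{theorem:JS}
An aperiodic ergodic relation $\cS$ on $(B,\nu)$ is stable if there are $T_n\in[\cS]$ and Borel sets $A_n\subset B$ such that
\begin{enumerate}
\item[(i)] $\nu(T_nE\,\triangle\,E)\to0$ for every Borel set $E\subset B$;
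\item[(ii)] $\nu\{x\mid T_n\varphi x\neq\varphi T_nx\}\to0$ and $\nu(\varphi A_n\,\triangle\,A_n)\to0$ for every $\varphi\in[\cS]$;
\item[(iii)] $\liminf_n\nu(T_nA_n\,\triangle\,A_n)>0$.
\end{enumerate}
\end{Theorem}

It suffices to check (i) on a generating algebra of sets. Given (i), it suffices to check (ii) on a countable family generating $\cS$, since every element of $[\cS]$ is piecewise a word in that family.

\subsection{Two elementary inequalities}

A \emph{partial involution} of a $\sigma$-finite measure space $(Z,\nu)$ is a measure preserving involution $\theta$ of a measurable subset of $Z$. For a function $p$ on $Z$ we let $p\circ\theta$ vanish off that subset. Given a finite family $(\theta_\varphi)_{\varphi\in K}$ of partial involutions and a set $V\subset Z$, put
\[
b(V)=\sum_{\varphi\in K}\nu\{z\in V\mid\theta_\varphi z\text{ is undefined or not in }V\}.
\]
The first lemma is the familiar level set argument of Namioka.

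\begin{Lemma}\label{lemma:level}
Let $\eps>0$.
\begin{enumerate}
\item[(i)] If $p\geq0$ is integrable and $\sum_\varphi\|p-p\circ\theta_\varphi\|_1<\eps\|p\|_1$, then some $V\subset\{p>0\}$ satisfies $b(V)<\eps\,\nu(V)<\infty$.
\item[(ii)] Such a function $p$ exists if the operator $\eta\mapsto|K|^{-1}\sum_\varphi\eta\circ\theta_\varphi$ on $L^2(Z)$ has norm one.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i) put $V_s=\{p>s\}$. Then $\int_0^\infty\nu(V_s)\,ds=\|p\|_1$ and $\int_0^\infty b(V_s)\,ds=\sum_\varphi\|(p-p\circ\theta_\varphi)_+\|_1$, so some $V_s$ will do. The operator in (ii) is self-adjoint and preserves positivity. Hence there are unit vectors $\eta\geq0$ for which all $\|\eta-\eta\circ\theta_\varphi\|_2$ are arbitrarily small. Take $p=\eta^2$.
\end{proof}

The second lemma is a tracial version of the box norm inequality from combinatorics. It plays the role of the trace estimate in \cite[Section 3.3]{JW26}. The symbol $\EE$ stands for uniform averages over finite index sets.

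\begin{Lemma}\label{lemma:box}
Let $T_{v,w}\in L(\cR)$, and let $y_w,z_v\in L(\cR)$ be contractions. Then
\[
\big|\EE_{v,w}\,\tau\big((y_wz_v)^*T_{v,w}\big)\big|^4\leq\EE_{w,w'}\big\|\EE_v\,T_{v,w}T_{v,w'}^*\big\|_2^2.
\]
\end{Lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives
\begin{align*}
\big|\EE_v\,\tau\big(z_v^*\,\EE_w y_w^*T_{v,w}\big)\big|^2
&\leq\EE_v\big\|\EE_w y_w^*T_{v,w}\big\|_2^2\\
&=\EE_{w,w'}\,\tau\big(y_{w'}y_w^*\,\EE_vT_{v,w}T_{v,w'}^*\big)
\leq\EE_{w,w'}\big\|\EE_vT_{v,w}T_{v,w'}^*\big\|_2.
\end{align*}
Now square and apply it once more.
\end{proof}

\section{Displacement and frames from equivariant measures}\label{section:frames}

A subgroup of $F$ has a closed set of fixed points. It can displace compact sets in the complement of this set, and its germs along this set form an amenable group. We now establish substitutes for both facts for subrelations, with a family of measures in place of the fixed set.

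From here until the end of Subsection \ref{subsection:matchings} we fix a subrelation $\cS$ of $\cR$ on a set $B$, and a finite set $K\subset[\cS]$ of involutions which contains the identity. We put $\mu_B=\mu|_B/\mu(B)$ and $c_\varphi(x)=c(\varphi x,x)$, so that $c_\varphi(\varphi x)=c_\varphi(x)^{-1}$ for $\varphi\in K$.

\subsection{Stationary and equivariant families}

Let $\sigma=(\sigma_x)_{x\in B}$ be a Borel family of probability measures on $\Sigma$, and put $\sigma^\varphi_x=(c_\varphi(x)^{-1})_*\sigma_{\varphi x}$. We call $\sigma$ \emph{equivariant} if $\sigma^\varphi_x=\sigma_x$ for all $\varphi\in K$ and almost all $x$. We call it \emph{stationary} if $\EE_\varphi\,\sigma_x^\varphi=\sigma_x$ for almost all $x$.

For symmetric random walks on groups of interval homeomorphisms, the next lemma is due to Deroin, Kleptsyn and Navas \cite{DKN07}.

\begin{Lemma}\label{lemma:stationary}
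Every stationary family is equivariant.
\end{Lemma}

\begin{proof}
Put $\bar\varphi(x,t)=(\varphi x,c_\varphi(x)t)$ and $\bar\sigma=\int\delta_x\otimes\sigma_x\,d\mu_B(x)$. Stationarity says that $\EE_\varphi\,\bar\varphi_*\bar\sigma=\bar\sigma$. Since $F$ preserves the order, it also says that
\[
H(x,t)=\sigma_x\{s\mid s<t\}+\tfrac12\sigma_x\{t\}
\]
satisfies $\EE_\varphi\,H\circ\bar\varphi=H$. Expanding the square, we find
\[
\EE_\varphi\int(H\circ\bar\varphi-H)^2\,d\bar\sigma=0.
\]
Fix $\varphi$ and a typical $x$, and let $\lambda=\sigma^\varphi_x-\sigma_x$. We have shown that $G(t)=\lambda\{s\mid s<t\}+\frac12\lambda\{t\}$ vanishes $\sigma_x$-almost everywhere. As $\sigma_x^\varphi\leq|K|\sigma_x$, it vanishes $|\lambda|$-almost everywhere. By Fubini's theorem,
\[
\big(\lambda\{s\mid s\leq t\}\big)^2=2\int_{s\leq t}G(s)\,d\lambda(s)=0
\]
for every $t\in\Sigma$. Thus $\lambda=0$.
\end{proof}

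Equivariant families exist, since $F$ fixes the least point of $\Sigma$, and they are closed under countable convex combinations. So we can fix one, denoted by $\sigma$ from now on, which maximizes $\mu\{x\mid\sigma_x(U)>0\}$ simultaneously for the countably many clopen sets $U$. For every equivariant $\sigma'$, every clopen $U$ and almost every $x$ we then have
\begin{equation}\label{eq:maximal}
\sigma_x(U)=0\quad\Longrightarrow\quad\sigma'_x(U)=0.
\end{equation}

\subsection{Displacement of supports}

\begin{Proposition}\label{proposition:displacement}
Let $U\subset\Sigma$ be clopen, let $E\subset\Sigma$ be finite, and put $U'=U\cup E$. Suppose that $\sigma_x(U)=0$ for all $x$ in a set $A\subset B$ of positive measure. Then there are $g\in F$ and $A'\subset A$ of positive measure such that
\begin{enumerate}
\item[(i)] $gx\in A$ and $(gx,x)\in\cS$ for all $x\in A'$;
\item[(ii)] $gU\cap U'=\emptyset=U\cap gU'$.
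\end{enumerate}
\end{Proposition}

\begin{proof}
Write $U$ as a finite union of cylinders. We may assume that $E$ contains their least points. Let $x_0$ have law $\mu_B$, let $\varphi_1,\varphi_2,\ldots$ be independent uniform elements of $K$, and put $x_n=\varphi_nx_{n-1}$ and $g_n=c(x_n,x_0)$. We claim that, for each $t\in\Sigma$,
\begin{equation}\label{eq:escape}
\frac1N\sum_{n<N}\PP(x_n\in A,\ g_nt\in U)\longrightarrow0.
\end{equation}
Let $\nu_N$ be the average over $n<N$ of the laws of $(x_n,g_nt)$. Its first marginal is $\mu_B$. By weak* compactness in $L^\infty(B)$, every subsequence of $(\nu_N)$ has a further subsequence which converges to a measure $\nu$ on all products of a Borel set with a clopen set. The preimage of such a product under $\bar\varphi$ is a countable union of such products, with disjoint first factors. Since the first marginal is fixed, the convergence holds on these preimages as well. Therefore $\EE_\varphi\,\bar\varphi_*\nu=\nu$, and the disintegration of $\nu$ is stationary. Lemma \ref{lemma:stationary} and \eqref{eq:maximal} give $\nu(A\times U)=0$, which proves \eqref{eq:escape}.

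The pairs $(x_0,x_n)$ and $(x_n,x_0)$ have the same law. Hence the averages of $\PP(x_0\in A,\ g_n^{-1}t\in U)$ tend to zero too. On the other hand, by the mean ergodic theorem, the averages of $\PP(x_0\in A,\ x_n\in A)$ converge to a limit which is at least $\mu_B(A)^2$. So for some $n$ it happens with positive probability that $x_0,x_n\in A$ and that neither $g_nE$ nor $g_n^{-1}E$ meets $U$. As $F$ is countable, we may also prescribe the value $g$ of $g_n$. This gives (i).

If two order intervals with least points intersect, then one contains the least point of the other. Thus $gU\cap U\neq\emptyset$ would force $gE$ or $g^{-1}E$ to meet $U$, and (ii) follows.
\end{proof}

\subsection{Almost invariant frames}

Equip $B\times\Fr$ with the product of $\mu_B$ and the counting measure. Each $\varphi\in K$ induces the partial involution
\[
\hat\varphi(x,f)=(\varphi x,c_\varphi(x)f).
\]

\begin{Proposition}\label{proposition:frames}
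For every $\eta>0$ there is a Borel family $(p_x)_{x\in B}$ of probability measures on $\Fr$ such that the function $p(x,f)=p_x(f)$ has the following properties:
\begin{enumerate}
\item[(i)] $p(x,f)>0$ implies $\sigma_x(U_f)=0$;
\item[(ii)] $\|p-p\circ\hat\varphi\|_1<\eta$ for all $\varphi\in K$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $0<\delta<1$ and $x\in B$. Call a cylinder \emph{heavy} if its $\sigma_x$-mass exceeds $\delta$. Call it \emph{light} if its mass lies in $(0,\delta]$ and its parent is heavy. A point is heavy if all cylinders containing it are heavy. Such a point has mass at least $\delta$, so the heavy points form a finite, possibly empty, list $z_1<\cdots<z_r$.

For $\ell\in\mathbb N^r$ let $I_i$ be the cylinder of depth $\ell_i$ containing $z_i$. Let $f(x,\ell)$ consist of $I_1,\ldots,I_r$ and of all light cylinders which are contained in no $I_i$. The heavy cylinders contained in no $I_i$ form a tree without infinite branches. This tree is finite by K\"onig's lemma, so $f(x,\ell)$ is a frame. Every point in the support of $\sigma_x$ is heavy or lies in a light cylinder. Hence $f(x,\ell)$ covers that support. For $L\in\mathbb N$ we let $p_x$ be the law of $f(x,\ell)$, where $\ell$ is uniform in $\{L+1,\ldots,2L\}^r$. Then (i) holds.

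Now fix $\varphi\in K$ and a typical $x$, and put $g=c_\varphi(x)$, so that $g_*\sigma_x=\sigma_{\varphi x}$. Choose $k$ such that $g$ and $g^{-1}$ are rigid on all cylinders of depth at least $k$. Suppose that $\delta$ is smaller than every nonzero mass which $\sigma_x$ or $\sigma_{\varphi x}$ gives to a cylinder of depth at most $k$. Then the parent of every light cylinder has depth at least $k$. It follows that $g$ maps the light cylinders of $x$ rigidly onto those of $\varphi x$. It also maps the heavy points of $x$ onto those of $\varphi x$, keeping their order. Consequently there is $d\in\mathbb Z^r$ with
\[
g\,f(x,\ell)=f(\varphi x,\ell+d)\qquad\text{whenever all }\ell_i\geq k.
\]
We conclude that $\sum_f|p(x,f)-(p\circ\hat\varphi)(x,f)|\to0$ as $L\to\infty$.

This sum is always at most $2$. Choose $\delta$ so small that the above supposition holds for all $\varphi\in K$ outside a set of $\mu_B$-measure less than $\eta/4$. Then (ii) holds for large $L$, by dominated convergence.
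\end{proof}

\section{Stability from commuting local maps}\label{section:stability}

In addition to $\cS$ and $K$, we now fix a Borel map $\pi$ from $B$ to a finite set. Our aim is to pair off the points of $B$ in a way which almost commutes with $K$ and almost preserves $\pi$. For $e=(y,x)\in\cS$ and $\varphi\in K$ we write $\varphi e=(\varphi y,\varphi x)$.

\subsection{The labelled jump cocycle}

Let $\Lambda$ be the abelian group of finitely supported functions from $[0,1]\sqcup\{*\}$ to $\mathbb Z$, with its natural standard Borel structure. For $x\in X$ and $g\in F$ put
\[
J(gx,x)=\log_2g'(0+)\,\delta_*+\sum_{t\in D}\log_2\frac{g'(t+)}{g'(t-)}\,\delta_{x(t)}\in\Lambda.
\]
So $J$ records each breakpoint by its label rather than by its position. Since $(gx)(gt)=x(t)$, the chain rule gives $J(z,x)=J(z,y)+J(y,x)$.

\begin{Lemma}\label{lemma:jump}
The cocycle $J$ has the following properties.
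\begin{enumerate}
\item[(i)] Distinct pairs in $\cR\setminus\Delta$ with a common endpoint have distinct values of $J$.
\item[(ii)] If $(y,x)\in\cR$, and $x$ and $y$ agree at the breakpoints of $g\in F$, then $J(gy,gx)=J(y,x)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) As $x$ is injective, $x$ and $J(gx,x)$ determine $g'$, and hence $g$. This settles pairs with the same source. Since $J(x,y)=-J(y,x)$, it also settles pairs with the same target. Finally suppose that $J(hgx,gx)=J(gx,x)$. Then $h'\circ g=g'$ off a finite set, so $(hg)'=(g')^2$. Thus $\int_0^1(g')^2=1=\int_0^1g'$, which forces $g$ to be the identity.

(ii) We have $J(gy,gx)=J(gy,y)+J(y,x)-J(gx,x)$, and the outer terms cancel.
\end{proof}

\begin{Definition}
A pair $e\in\cS\setminus\Delta$ is \emph{$\varphi$-parallel} if $J(\varphi e)=J(e)$ and if, for each of $e$ and $\varphi e$, the two endpoints have the same value of $\pi$. Let $\theta_\varphi$ be the restriction of $e\mapsto\varphi e$ to the $\varphi$-parallel pairs. This is a partial involution of $(\cS\setminus\Delta,\tmu)$. We define contractions $P$ on $L^2(\cS)$ and $Q$ on $L^2(\cS\setminus\Delta)$ by
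\[
(P\xi)(y,x)=\EE_\varphi\,\xi(\varphi y,x),\qquad Q\xi=\EE_\varphi\,\xi\circ\theta_\varphi.
\]
\end{Definition}

\subsection{Local maps}

We say that two points of $X$ \emph{agree on} $U'\subset\Sigma$ if their restrictions to $U'\cap D$ coincide.

\begin{Definition}
Let $U\subset U'\subset\Sigma$. A map $a\in[[\cR]]$ is \emph{$(U,U')$-local} if, for every $x$ in its domain, the element $k=c(ax,x)$ is supported in $U$, and if $ay$ is defined and equal to $ky$ for every $y\in X$ which agrees with $x$ on $U'$.
\end{Definition}

\begin{Lemma}\label{lemma:local}
Let $a$ and $a'$ be $(U,U')$-local, and let $g\in F$ satisfy $gU\cap U'=\emptyset=U\cap gU'$. Then $a$ commutes with $ga'^{-1}g^{-1}$.
\end{Lemma}

\begin{proof}
Elements supported in $U$ preserve $U'$, and hence preserve agreement on $U'$. So $a'^{-1}$ is $(U,U')$-local, and $a''=ga'^{-1}g^{-1}$ is $(gU,gU')$-local. The map $a''$ changes no label in $U'$, and $a$ changes no label in $gU'$. Thus $aa''$ and $a''a$ are both defined exactly on the intersection of the two domains. There they apply the same two elements of $F$ in opposite orders. These elements commute, as they are supported in disjoint sets.
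\end{proof}

\subsection{A dichotomy for two operator norms}

\begin{Theorem}\label{theorem:norm}
At least one of the operators $P$ and $Q$ has norm one.
\end{Theorem}

\begin{proof}
Fix $\eps>0$. We will show that $\max(\|P\|,\|Q\|)\geq|K|^{-8\eps}$. This suffices, since $P$ and $Q$ do not depend on $\eps$.

\smallskip
\emph{Step 1: Approximation by finitely many labels.}
Let $\eta>0$. There are Borel functions $\tilde c_\varphi\colon X\to F$, for $\varphi\in K$, and $\tilde\pi$ on $X$ which take finitely many values, depend only on the labels in a finite set $D_0\subset D$, and coincide with $c_\varphi$ and $\pi$ on a set $B_0\subset B$ with $\mu_B(B_0)>1-\eta$. We enlarge $D_0$ so that it contains the breakpoints of all values of all $\tilde c_\varphi$.

Take $p$ from Proposition \ref{proposition:frames}. Choose a finite set $\cF\subset\Fr$ such that $p$ has mass less than $2\eta$ outside $B_0\times\cF$. If $\eta$ is small enough, Lemma \ref{lemma:level}(i) applies to the restriction of $p$ to $B_0\times\cF$. It yields a set $\Omega\subset B_0\times\cF$ of positive measure with two properties. First, $\sigma_x(U_f)=0$ for $(x,f)\in\Omega$. Second, the set
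\[
\partial\Omega=\{\omega\in\Omega\mid\text{some }\hat\varphi\omega\text{ is undefined or not in }\Omega\}
\]
has relative measure less than $\eps$ in $\Omega$.

\smallskip
\emph{Step 2: Many words stay in $\Omega$.}
A word $w=(\varphi_1,\ldots,\varphi_n)\in K^n$ \emph{survives} at $\omega\in\Omega$ if $\hat\varphi_j\cdots\hat\varphi_1\omega$ is defined and lies in $\Omega$ for all $j\leq n$. Let $s_n(\omega)$ be the proportion of such words.

Consider the random walk $(\omega_j)$ on $\Omega$ which applies a uniformly chosen $\hat\varphi$, but stands still if the result is undefined or outside $\Omega$. The normalized measure on $\Omega$ is stationary for it. By Birkhoff's theorem, the frequency of visits to $\partial\Omega$ converges almost surely, and the limit has mean less than $\eps$. So the limit is below $2\eps$ with probability greater than $1/2$, for a set of starting points $\omega$ of positive measure. For such $\omega$ and large $n$, at least half of the words in $K^n$ produce at most $2\eps n$ visits to $\partial\Omega$.

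In each of these words, replace the blocked letters by the identity. The new word survives and has the same trajectory. As letters are changed only during visits to $\partial\Omega$, this replacement is at most $|K|^{2\eps n}$-to-one. Hence there are $f\in\cF$ and a set $A$ of positive measure, with $A\times\{f\}\subset\Omega$, such that for every $x\in A$
\begin{equation}\label{eq:survival}
s_n(x,f)\geq\tfrac12|K|^{-2\eps n}\qquad\text{for all large }n.
\end{equation}

\smallskip
\emph{Step 3: Surviving words extend to local maps.}
Put $U=U_f$ and
\[
U'=U\cup\bigcup\{k^{-1}D_0\mid k\in F,\ kf\text{ is defined and lies in }\cF\}.
\]
The set $U'\setminus U$ is finite, because on each cylinder of $f$ the elements $k$ in question induce only finitely many maps. For each $f'\in\cF$ in the orbit of $f$ choose $k_{f'}\in F$ with $k_{f'}f'=f$. For $w\in K^n$ let $u_{w,f'}\in[[\cS]]$ be the restriction of $\varphi_n\cdots\varphi_1$ to those $x$ for which $(x,f)\in\Omega$ and $w$ survives at $(x,f)$ with final frame $f'$. We claim that $k_{f'}u_{w,f'}$ is a restriction of a $(U,U')$-local map $a_{w,f'}$.

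Put $\tilde\varphi x=\tilde c_\varphi(x)x$ for those $x\in X$ which satisfy $\tilde c_\varphi(\tilde c_\varphi(x)x)=\tilde c_\varphi(x)^{-1}$. This is a partial involution of $X$, and $\tilde\varphi x=\varphi x$ whenever $x,\varphi x\in B_0$. Write $x_j=\tilde\varphi_j\cdots\tilde\varphi_1x$ and $g_j=c(x_j,x)$ for $0\leq j\leq n$. Define $a_{w,f'}x=k_{f'}x_n$ on the set of all $x\in X$ for which every $x_j$ is defined, every $g_jf$ is defined and lies in $\cF$, and $g_nf=f'$. This map is injective and extends $k_{f'}u_{w,f'}$. By \eqref{eq:support}, the element $k_{f'}g_n$ is supported in $U$.

Let $x$ lie in the domain of $a_{w,f'}$, and let $y$ agree with $x$ on $U'$. Since $g_j^{-1}D_0\subset U'$, the points $g_jx$ and $g_jy$ agree on $D_0$ for every $j$. Induction on $j$ therefore gives
\begin{equation}\label{eq:parallel}
\tilde\varphi_j\cdots\tilde\varphi_1y=g_jy
\quad\text{and}\quad
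(g_jy)|_{D_0}=(g_jx)|_{D_0}\qquad(0\leq j\leq n).
\end{equation}
This proves the claim.

\smallskip
\emph{Step 4: Reversing the order of two words.}
Apply Proposition \ref{proposition:displacement} to $U$, $U'$ and $A$, obtaining $g$ and $A'$. Let $h\in[[\cS]]$ be the restriction of $g$ to $A'$. For frames $f_1,f_2\in\cF$ in the orbit of $f$, and for $v,w\in K^n$, put
\[
T_{v,w}=k_{f_1}u_{v,f_1}\,h\,u_{w,f_2}^*k_{f_2}^*.
\]
The number $\tau(T_{v,w}^*T_{v,w})$ is the measure of the set of $x\in A'$ for which $u_{w,f_2}x$ and $u_{v,f_1}gx$ are defined. Averaging over $v,w$ and summing over $f_1,f_2$ gives $\int_{A'}s_n(x,f)\,s_n(gx,f)\,d\mu(x)$. By \eqref{eq:survival}, for each large $n$ we can thus choose $f_1,f_2$ such that
\begin{equation}\label{eq:lower}
\EE_{v,w}\,\tau(T_{v,w}^*T_{v,w})\geq\kappa\,|K|^{-4\eps n},\qquad\kappa=\frac{\mu(A')}{8|\cF|^2}.
\end{equation}
By Step 3 and Lemma \ref{lemma:local}, the map $T_{v,w}$ is a restriction of
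\[
a_{v,f_1}\,g\,a_{w,f_2}^*=(g\,a_{w,f_2}^*g^{-1})(a_{v,f_1}g)=:y_wz_v.
\]
Hence $(y_wz_v)^*T_{v,w}=T_{v,w}^*T_{v,w}$. Now Lemma \ref{lemma:box} and \eqref{eq:lower} give
\begin{equation}\label{eq:box}
\kappa^4|K|^{-16\eps n}\leq\EE_{w,w'}\big\|\EE_v\,u_{v,f_1}\,\xi_{w,w'}\,u_{v,f_1}^*\big\|_2^2,
\end{equation}
where $\xi_{w,w'}=h\,u_{w,f_2}^*u_{w',f_2}h^*$. Every partial bijection in \eqref{eq:box} belongs to $[[\cS]]$.

\smallskip
\emph{Step 5: Comparison with $P$ and $Q$.}
Split the graph of $\xi_{w,w'}$ into its diagonal part $\xi^0_{w,w'}$ and its off-diagonal part $\xi^1_{w,w'}$. Conjugation by partial bijections preserves this orthogonal decomposition. The number $\|\xi^0_{w,w'}\|_2^2$ is at most the measure of the set of $x\in B$ which the words $w$ and $w'$ send to the same point. So the diagonal parts contribute to \eqref{eq:box} at most
\[
\EE_{w,w'}\|\xi^0_{w,w'}\|_2^2\leq\|P^n\mathbf 1_{\Delta\cap\cS}\|_2^2\leq\|P\|^{2n}.
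\]

Let $(y,x)$ belong to $\xi^1_{w,w'}$. By \eqref{eq:support}, the element $c(y,x)$ is supported in $gU$, which is disjoint from $U'$. Hence $x$ and $y$ agree on $U'$. Suppose that both lie in the domain of $u_{v,f_1}$. Then both trajectories along $v$ stay in $B_0$, and \eqref{eq:parallel} applies to them. At each step they use the same element of $F$, whose breakpoints lie in $D_0$. At all times they agree on $D_0$, and so they have equal values of $\pi$. By Lemma \ref{lemma:jump}(ii), each letter $\varphi$ of $v$ is therefore applied to a $\varphi$-parallel pair. This means that, pointwise on $\cS\setminus\Delta$,
\[
0\leq\EE_v\,u_{v,f_1}\,\xi^1_{w,w'}\,u_{v,f_1}^*\leq Q^n\xi^1_{w,w'}.
\]
Since $\|\xi^1_{w,w'}\|_2\leq1$, we conclude that
\[
\kappa^4|K|^{-16\eps n}\leq\|P\|^{2n}+\|Q\|^{2n}
\]
for all large $n$. Taking $2n$-th roots completes the proof.
\end{proof}

\begin{Remark}
The local maps $a_{w,f'}$ usually do not belong to $[[\cS]]$. They occur only as test operators in Lemma \ref{lemma:box}. This is where we use that $\mu$ is invariant under all of $F$, and not only under $\cS$.
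\end{Remark}

\subsection{Almost invariant matchings}\label{subsection:matchings}

\begin{Definition}
A \emph{matching} is a Borel set $V\subset\cS\setminus\Delta$ in which distinct pairs have no common endpoint. It is \emph{perfect} if almost every point of $B$ is an endpoint. A pair $e=(y,x)\in V$ is \emph{defective} for $(K,\pi)$ if $\pi(x)\neq\pi(y)$ or if $\varphi e\notin V$ for some $\varphi\in K$. We write $\dft(V)$ for the $\tmu$-measure of the set of defective pairs.
\end{Definition}

\begin{Proposition}\label{proposition:local}
If $\cS$ is aperiodic and $\eps>0$, then there is a matching $V$ with $\dft(V)<\eps\,\tmu(V)$.
\end{Proposition}

\begin{proof}
We treat the two cases of Theorem \ref{theorem:norm} separately.

Suppose that $\|P\|=1$. Apply Lemma \ref{lemma:level} to the maps $(y,x)\mapsto(\varphi y,x)$ on $\cS$, and consider the fibres of the resulting set over the source. For a set of $x$ of positive measure, this gives a nonempty finite subset $\Phi_x$ of the $\cS$-class of $x$ with $\sum_\varphi|\varphi\Phi_x\setminus\Phi_x|<\eps|\Phi_x|$. On a smaller set $A$ of positive measure we can enumerate $\Phi_x$ without repetition as $\gamma_1x,\ldots,\gamma_kx$, with fixed $\gamma_i\in[\cS]$. Shrink $A$ further so that the sets $\gamma_iA$ are pairwise disjoint, and so that neither the values $\pi(\gamma_ix)$ nor the validity of the equations $\varphi\gamma_ix=\gamma_jx$ depend on $x\in A$. By aperiodicity there is $\psi\in[[\cS]]$ whose domain and range are disjoint subsets of $A$ of positive measure. The pairs $(\gamma_i\psi x,\gamma_ix)$ form a matching. Such a pair can be defective only if $\varphi\gamma_ix\notin\Phi_x$ for some $\varphi$, which gives the required bound.

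Suppose now that $\|Q\|=1$, and let $0<\eta<1$. Lemma \ref{lemma:level}, applied to the maps $\theta_\varphi$, gives $V_0\subset\cS\setminus\Delta$ with $b(V_0)<\eta\,\tmu(V_0)<\infty$. Almost every $e\in V_0$ shares an endpoint with only finitely many other pairs of $V_0$. By Lemma \ref{lemma:jump}(i), none of these has the value $J(e)$. Using a refining sequence of finite Borel partitions of $\Lambda$ which separates points, we find a partition $\Lambda=\Lambda_1\sqcup\cdots\sqcup\Lambda_m$ and a set $V'\subset V_0$ with $\tmu(V_0\setminus V')<\eta\,\tmu(V_0)$ such that each
\[
V_i=V'\cap J^{-1}(\Lambda_i)\qquad(1\leq i\leq m)
\]
is a matching. The maps $\theta_\varphi$ preserve $J$, and hence
\[
\sum_{i=1}^m\dft(V_i)\leq\sum_{i=1}^mb(V_i)=b(V')\leq\frac{(1+|K|)\eta}{1-\eta}\sum_{i=1}^m\tmu(V_i).
\]
For small $\eta$, one of the $V_i$ is as required.
\end{proof}

\subsection{Proof of the main results}

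The matching just obtained may have very small measure. We enlarge it by exhaustion, in the spirit of Marrakchi's local characterization of stability \cite{Ma18}. We include the argument because $\cS$ need not be ergodic.

\begin{Proposition}\label{proposition:perfect}
Let $\cS$ be an aperiodic subrelation of $\cR$ on $B$, let $K$ and $\pi$ be as above, and let $\eps>0$. Then there is a perfect matching $V$ with $\dft(V)\leq(1+2|K|)\eps$.
\end{Proposition}

\begin{proof}
We construct matchings $V_i$ by transfinite induction. Let $B_i$ be the set of points of $B$ which are not endpoints of any $V_j$ with $j<i$, and suppose that $\mu(B_i)>0$. For $\varphi\in K$ and $x\in B_i$ put $\varphi_ix=\varphi x$ if $\varphi x\in B_i$, and $\varphi_ix=x$ otherwise. Then $K_i=\{\varphi_i\mid\varphi\in K\}$ consists of involutions in the full group of the aperiodic relation $\cS|_{B_i}$. Proposition \ref{proposition:local} provides a matching $V_i$ in $\cS|_{B_i}$ whose defect $d_i$ for $(K_i,\pi|_{B_i})$ is less than $\eps\,\tmu(V_i)$. The process stops at a countable ordinal. Then $V=\bigcup_iV_i$ is a perfect matching, and $\sum_id_i\leq\eps$.

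Suppose that $e\in V_i$ is defective in $V$, but not in $V_i$. Then $e$ has an endpoint $x$ with $\varphi x\notin B_i$ for some $\varphi\in K$. So $y=\varphi x$ is an endpoint of a pair $e'\in V_j$ with $j<i$. Since $\varphi_jy=x$ is not an endpoint of $V_j$, the pair $e'$ is defective in $V_j$. For each $\varphi$, these points $x$ therefore form a set of measure at most $2\sum_jd_j$. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Choose an increasing sequence of finite sets $K_n\subset[\cS]$ of involutions, containing the identity, whose union generates $\cS$. Choose finite-valued maps $\pi_n$ whose level sets form a refining sequence of partitions that generates the Borel sets of $B$. By Proposition \ref{proposition:perfect} there are perfect matchings $V_n$ with defect at most $2^{-n}$ for $(K_n,\pi_n)$. Let $T_n\in[\cS]$ exchange the endpoints of each pair of $V_n$, and let $A_n$ be the set of sources. Then $T_nA_n=B\setminus A_n$ up to a null set. Outside a set $E_n$ with $\mu(E_n)\leq2^{1-n}$ we have, for all $\varphi\in K_n$,
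\[
\pi_n(T_nx)=\pi_n(x),\qquad T_n\varphi x=\varphi T_nx,\qquad\mathbf 1_{A_n}(\varphi x)=\mathbf 1_{A_n}(x).
\]
As $\sum_n\mu(E_n)<\infty$, almost every ergodic component $\nu$ of $\mu_B$ satisfies $\nu(E_n)\to0$, and $\nu(T_nA_n\,\triangle\,A_n)=1$ for all $n$. By Theorem \ref{theorem:JS} and the comment after it, $(\cS,\nu)$ is stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:main}]
A stable relation is a product of two aperiodic relations, and it inherits nontrivial asymptotically invariant sets from $\cR_0$. This gives (i). For (ii), equip the action of $\Gamma$ with a typical ergodic component of the measure. For (iii), a factor $N$ between $L^\infty(X)$ and $L(\cR)$ equals $L(\cS)$ for an ergodic subrelation $\cS$ on $X$ \cite{Ao03}. Since $\mu$ has no atoms, $\cS$ is aperiodic. Theorem \ref{theorem:main} now yields $N\cong N\mathbin{\bar\otimes}L(\cR_0)$.
\end{proof}

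\begin{Remark}
Cutting along the level sets of $J$ keeps us inside $L^2(\cS)$, but it need not preserve $L^2(N)$ for a general subfactor $N\subset L(\cR)$. Our argument therefore does not decide whether subfactors which do not contain $L^\infty(X)$ are McDuff as well.
\end{Remark}

\end{document}
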